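\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\newcommand{\eps}{\varepsilon}
\newcommand{\W}{\mathcal W}
\newcommand{\R}{\mathbb R}

\begin{document}
\title{Sharp curvature estimates for closed Ricci flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that along a closed Ricci flow of any dimension the $L^1$ norm of the curvature tensor stays bounded up to the first singular time, and that the curvature lies in weak $L^2$ of space-time. Both exponents are optimal, and no Type I bound is assumed. The estimates follow from sharp volume bounds for the quantitative strata, which rest on a monotonicity formula for the harmonic mean of several conjugate heat kernels.
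\end{abstract}
\maketitle

\section{Introduction}

Let $(M^n,g(t))_{t\in[0,T)}$, with $n\geq2$ and $T<\infty$, be a Ricci flow on a closed connected manifold. We ask how integrable its curvature remains as $t\to T$. Under the Type I bound $|\Rm|\leq B/(T-t)$, Gianniotis \cite[Theorem 1.1]{G1} showed that
\[
\sup_t\int_M|\nabla^j\Rm|^{\frac p{j+2}}\,d\vol_{g(t)}
\qquad\text{and}\qquad
\int_0^T\!\!\int_M|\nabla^j\Rm|^{\frac{p+2}{j+2}}\,d\vol_{g(t)}dt
\]
are finite for $0<p<2$, and for $0<p<3$ on four-manifolds with positive isotropic curvature. We reach the endpoint and remove the Type I bound.

\begin{theorem}\label{thm:main}
Let $(M^n,g(t))_{t\in[0,T)}$, $T<\infty$, be any closed Ricci flow. For every integer $j\geq0$ there is $C_j=C(g(0),T,j)$ such that
\begin{align}
\int_M|\nabla^j\Rm|^{\frac2{j+2}}\,d\vol_{g(t)}&\leq C_j&&\text{for all }t\in[0,T),\label{eq:main1}\\
\int_0^T\vol_{g(t)}\big(\{|\nabla^j\Rm|>r^{-j-2}\}\big)\,dt&\leq C_jr^4&&\text{for all }r>0.\label{eq:main2}
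\end{align}
At $t=T$, \eqref{eq:main1} holds on the open set where the curvature stays locally bounded. If $n=4$ and $g(0)$ has positive isotropic curvature, then \eqref{eq:main1} holds with the exponent $\frac3{j+2}$.
\end{theorem}

The flow on $\mathbb S^2\times\mathbb T^{n-2}$ shows that for $j=0$ neither exponent can be raised, and that \eqref{eq:main2} cannot be replaced by a space-time $L^2$ bound. The flow on $\mathbb S^3\times\mathbb S^1$ shows that $3/2$ is optimal under positive isotropic curvature.

For general closed flows, the space-time $L^{2-\eps}$ estimate is due to Bamler \cite{B3}, and the $L^{1-\eps}$ estimate on time-slices to Fang--Li \cite{FL1}; see Kleiner--Lott \cite{KL} for dimension three. The $L^1$ bound was known in two cases. For Type I flows it was proved by Gianniotis \cite{G3} when $n=3$ and by Gianniotis--Leskas \cite{GL} for all $n$. Without the Type I bound it was proved for $n\leq4$ by Fang--Li \cite{FL2}, together with the sharp space-time volume estimate. Theorem \ref{thm:main} establishes the general case, which is formulated as an expectation in \cite{GL}. With Topping's estimate \cite{T} it recovers the three-dimensional diameter bound of \cite{FL2}, and it bounds the diameter of four-dimensional flows with positive isotropic curvature.

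Our strategy descends from the work of Naber--Valtorta \cite{NV}, Jiang--Naber \cite{JN} and, above all, Cheeger--Jiang--Naber \cite{CJN}. It requires splitting maps whose Hessian energy is bounded \emph{linearly} by the drop of the entropy, since only the drop itself is known to be summable over scales. For Type I flows, sharp splitting maps were constructed in \cite{G2}. In general there is a difficulty: the entropy at $x$ controls an integral against the conjugate heat kernel $K_x$, and the kernels at different points have unbounded ratios. The estimate of \cite{FL2} involves the square root of the entropy drop, which is then summed by means of a \L ojasiewicz inequality for cylinders.

We obtain the linear estimate in two stages. First, an exact computation gives it when the weight is the harmonic mean of the kernels involved. Second, if $x$ is surrounded by almost selfsimilar points, then $K_x$ is dominated by a sum of such harmonic means, outside a set which hypercontractivity allows us to neglect. A typical point fails to be surrounded at only boundedly many scales. No \L ojasiewicz inequality is used.

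We now describe the results in more detail. Let $\mathcal C(n,Y)$ be the class of Ricci flows $(M^n,g(t))_{t\in[-4,0]}$ on closed connected manifolds whose Perelman entropy satisfies $\boldsymbol\mu(g(-4),\tau)\geq-Y$ for $0<\tau\leq4$. Write $M_t=M\times\{t\}$, and let $|\cdot|$ denote space-time volume.

In Section \ref{sec:mono} we recall the space-time distance $d$ and prove the monotonicity formula. Balls $B(x,r)$ refer to $d$. In the next two theorems $\mathcal B=B(x_0,\frac14)\cap(M\times[-1,0])$, where $x_0\in M\times[-1,0]$ is arbitrary.

In Section \ref{sec:strat} we study the quantitative strata $\mathcal P^k_{\eps,r}\subset\mathcal S^k_{\eps,r}$, in the spirit of Cheeger--Naber \cite{CN}. Roughly, $x\in\mathcal S^k_{\eps,r}$ if at no scale above $r$ does the flow at $x$ resemble a shrinking soliton that splits $\R^{k+1}$. In the parabolic stratum $\mathcal P^k_{\eps,r}$, invariance in time also counts, as two symmetries. The following theorem removes the arbitrarily small loss in the exponent from \cite[Theorem 1.2]{G1} and, for $k\geq n-3$, from \cite[Proposition 11.2]{B3}.

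\begin{theorem}\label{thm:vol}
Consider a flow in $\mathcal C(n,Y)$, and let $0\leq k\leq n-2$ and $0<r\leq\eps\leq\frac14$. There is $C=C(n,Y,\eps)$ such that, for every $t$, the set $\mathcal S^k_{\eps,r}\cap\mathcal B\cap M_t$ is covered by $Cr^{-k}$ balls of radius $r$, and
\[
\vol_{g(t)}(\mathcal S^k_{\eps,r}\cap\mathcal B\cap M_t)\leq Cr^{n-k}.
\]
If $k\geq n-3$, then $\mathcal P^k_{\eps,r}\cap\mathcal B$ is covered by $Cr^{-k}$ balls of radius $r$, and $|\mathcal P^k_{\eps,r}\cap\mathcal B|\leq Cr^{n+2-k}$.
\end{theorem}

In Section \ref{sec:curv} we estimate the curvature radius
\[
r_{\Rm}(z,t)=\sup\{r\leq1:\ |\Rm|\leq r^{-2}\text{ on }B_{g(t)}(z,r)\times[t-r^2,t]\},
\]
and deduce Theorem \ref{thm:main} from the following uniform result.

\begin{theorem}\label{thm:radius}
There is $C=C(n,Y)$ such that every flow in $\mathcal C(n,Y)$ satisfies, for all $t$ and all $r>0$,
\[
\int_{\mathcal B\cap M_t}r_{\Rm}^{-2}\,d\vol_{g(t)}\leq C,
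\qquad
|\{r_{\Rm}<r\}\cap\mathcal B|\leq Cr^4.
\]
\end{theorem}

\section{A monotonicity formula for several conjugate heat kernels}\label{sec:mono}

\subsection{Perelman's pointed entropy}
For a space-time point $x$ with time coordinate $t_x$, put $\tau_x=t_x-t$. Let $K_x=(4\pi\tau_x)^{-n/2}e^{-f_x}$ be the conjugate heat kernel based at $x$, let $d\nu_x=K_x\,d\vol_{g(t)}$, and let $\nu_{x,\tau}$ be this measure at time $t_x-\tau$. Integrals with no measure indicated are taken against $d\vol_{g(t)}$. We write $\Box=\partial_t-\Delta$ and $\Box^*=-\partial_t-\Delta+R$, and call $u$ \emph{caloric} if $\Box u=0$. Set
\[
E_x=\Ric+\nabla^2f_x-\frac g{2\tau_x},\qquad
w_x=\tau_x(2\Delta f_x-|\nabla f_x|^2+R)+f_x-n.
\]
By \cite{P}, for a flow in $\mathcal C(n,Y)$ the entropy $\W_x(\tau)=\int w_x\,d\nu_{x,\tau}$ satisfies
\begin{equation}\label{eq:W}
-Y\leq\W_x\leq0,\qquad \W_x'(\tau)=-2\tau\int|E_x|^2\,d\nu_{x,\tau}.
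\end{equation}
The equation $\Box^*K_x=0$ and the contracted Bianchi identity give
\begin{equation}\label{eq:id}
\Box(\tau_xf_x)=-w_x-\tfrac n2,\qquad K_x\nabla w_x=2\tau_x\Div(K_xE_x),
\end{equation}
as well as $\Div(K_x\Ric)=K_x(\nabla\tr E_x-\Div E_x)$. Integrating the last identity by parts twice, we find for any function $\phi$
\begin{equation}\label{eq:ricphi}
\Big|\int\langle\Ric,\nabla^2\phi\rangle\,d\nu_x\Big|\leq C\int|E_x|\big(|\nabla^2\phi|+|\nabla\phi||\nabla f_x|\big)\,d\nu_x.
\end{equation}
For caloric $u$, the energy $D_x(u,\tau)=\int|\nabla u|^2d\nu_{x,\tau}$ satisfies
\begin{equation}\label{eq:D}
\partial_\tau D_x=2\int|\nabla^2u|^2d\nu_{x,\tau},\qquad
\int|u-u(x)|^2d\nu_{x,\tau}=2\int_0^\tau D_x(u,\sigma)\,d\sigma.
\end{equation}

\subsection{Heat kernel estimates}
We use the following known facts. Here $x\in M\times[-2,0]$, $\tau\leq\frac12$, $t=t_x-\tau$, $\nu=\nu_{x,\tau}$ and $C=C(n,Y)$.

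\begin{enumerate}
\item[(H1)] $R\geq-n/2$ and $\tau\int(|\nabla f_x|^2+R)\,d\nu\leq n/2$ \cite[Section 5]{B1}. Also, $\frac d{dt}\int R\,d\nu_x=2\int|\Ric|^2d\nu_x$.
\item[(H2)] If $\int\phi\,d\nu=0$, then $\int|\phi|^qd\nu\leq C(q)\tau^{q/2}\int|\nabla\phi|^qd\nu$ for $q\geq1$ \cite{HN}, \cite[Theorem 11.1]{B1}. Moreover $\int e^\phi d\nu\leq\exp(\tau\sup|\nabla\phi|^2)$, by the logarithmic Sobolev inequality of \cite{HN}.
\item[(H3)] If $\phi\geq0$, $\Box\phi\leq0$, $1<q\leq q'$ and $\tau/\tau'\geq(q'-1)/(q-1)$, then $\|\phi\|_{L^{q'}(\nu_{x,\tau'})}\leq\|\phi\|_{L^q(\nu)}$ \cite[Theorem 12.1]{B1}. By comparison, this applies to $(|\nabla u|-c)_+$ for caloric $u$ and constant $c$.
\item[(H4)] There is a point $z$, a \emph{center} of $\nu$, with $\int d_{g(t)}^2(z,\cdot)\,d\nu\leq C\tau$ and $f_x\geq d^2_{g(t)}(z,\cdot)/(C\tau)-C$. For fixed $z'\in M_t$, the function $x\mapsto(f_x(z')+C)^{1/2}$ is $C\tau^{-1/2}$-Lipschitz on $M_{t+\tau}$. See \cite[Proposition 3.12, Theorems 7.2 and 7.5]{B1}.
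\item[(H5)] There is $\alpha_0(n)\in(0,1)$ such that $\int e^{\alpha_0f_x}d\nu\leq C$ and
\[
\tau\int_{\tau/2}^\tau\int\big(|\Ric|^2+|\nabla^2f_x|^2+|\nabla f_x|^4\big)e^{\alpha_0f_x}\,d\nu_{x,\sigma}\,d\sigma\leq C.
\]
See \cite[Section 6]{B3}, in particular Proposition 6.2.
\end{enumerate}

\subsection{The space-time distance}
The Wasserstein distance $d^{\,t}_{W_1}(\nu_x,\nu_y)$ at time $t$ is nondecreasing in $t$. Following Fang--Li \cite{FL1}, define a metric by
\[
d(x,y)=\inf_{-3\leq t\leq\min(t_x,t_y)}\max\Big\{\sqrt{\max(t_x,t_y)-t},\ d^{\,t}_{W_1}(\nu_x,\nu_y)\Big\}.
\]
Note that $|t_x-t_y|\leq d(x,y)^2$. For $x\in M\times[-1,0]$ and $r\leq1$,
\begin{equation}\label{eq:balls}
\vol_{g(t)}(B(x,r)\cap M_t)\leq Cr^n,\qquad C^{-1}r^{n+2}\leq|B(x,r)|\leq Cr^{n+2};
\end{equation}
see \cite[Theorem 9.8]{B1} and \cite[Section 3]{FL1}. Hence $d$ is \emph{doubling}: for $s\leq1$, a subset of $M\times[-1,0]$ of diameter at most $r\leq\frac12$ contains at most $Cs^{-n-2}$ points at mutual distance at least $sr$.

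Let $r=r_{\Rm}(x)$. By Shi's estimates there is a time-independent function $\chi:M\to[0,1]$, supported in $B_{g(t_x)}(x,r/2)$, with $\chi(x)=1$ and $r|\nabla\chi|+r^2|\Delta\chi|\leq C$ for $\tau_x\leq r^2/2$. So for $t_y=t_x$ and $\tau\leq r^2/2$,
\begin{equation}\label{eq:chi}
\Big|\chi(y)-\int\chi\,d\nu_{y,\tau}\Big|\leq C\tau/r^2.
\end{equation}
Comparing $x$ and $y$ at $\tau=c_0^2r^2$, for a small $c_0(n,Y)>0$, shows that $\chi(y)>0$ if $d(x,y)\leq c_0r$. Thus
\begin{equation}\label{eq:rrm}
t_y=t_x,\quad d(x,y)\leq c_0\,r_{\Rm}(x)\quad\Longrightarrow\quad r_{\Rm}(y)\geq\tfrac12r_{\Rm}(x).
\end{equation}

\subsection{Blow-up sequences and change of base point}
A \emph{blow-up sequence} is a sequence of flows in $\mathcal C(n,Y)$, parabolically rescaled by factors tending to infinity. All base points are taken from the rescaled copy of $M\times[-1,0]$. We suppress the index $i$ of the sequence. Statements are meant for large $i$, and the constants $C,c>0$, including those in $O(\cdot)$, are independent of $i$. Note that $R\geq-o(1)$.

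The next lemma is a form of Bamler's comparison of kernels \cite[Section 8]{B3}. We include the short proof.

\begin{lemma}\label{lem:base}
There is $L=L(n,Y)\geq4$ with the following property. In a blow-up sequence, let $d(x,y)\leq1$ and $d(x',y)\leq1$, and put $\Gamma=K_x/K_y+K_y/K_x$. For fixed $T>L$ we have $\int\Gamma^4d\nu_{y,\tau}\leq C(n,Y)$ when $L\leq\tau\leq T$, and
\[
\int_L^T\!\!\int\big(|\Ric|^2+|\nabla^2f_{x'}|^2+|\nabla f_{x'}|^4\big)\Gamma^4\,d\nu_{y,\tau}\,d\tau\leq C(n,Y,T).
\]
\end{lemma}

\begin{proof}
Let $t^*=\max(t_x,t_y)-1$, and fix a point $z'$ at which $\tau_y\geq L$. Let $\psi$ be the function on $M_{t^*}$ given by (H4), so that $|\nabla\psi|\leq CL^{-1/2}\leq1$. Its means $m_x,m_y$ with respect to $\nu_x,\nu_y$ differ by at most $1$. By the reproduction formula, $e^{-f_x(z')}$ is comparable to $\int e^{-\psi^2}d\nu_x$. Bound this integral below by Jensen's inequality, and above using $\psi^2\geq m_x^2+2m_x(\psi-m_x)$. With (H2) this gives
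\[
(1-C/L)m_x^2-C\leq f_x(z')\leq m_x^2+C,
\]
and likewise for $y$. For large $L$ we conclude that $|f_x-f_y|\leq\frac{\alpha_0}{10}f_y+C$. The same holds for $x'$, and both claims follow from (H5).
\end{proof}

\subsection{The harmonic mean}
The following formula holds on every closed Ricci flow. We abbreviate $K_{x_j},f_{x_j},\dots$ to $K_j,f_j,\dots$.

\begin{theorem}\label{thm:mono}
Let $x_0,\dots,x_l$ be space-time points, let $a_0,\dots,a_l\in\R$, and put
\[
V=\sum_ja_j\tau_jf_j,\qquad \rho=\Big(\sum_jK_j^{-1}\Big)^{-1},\qquad\pi_j=\rho/K_j.
\]
Then $\Box^*\rho=2\sum_jK_j|\nabla\pi_j|^2\geq0$. If $\sum a_j=0$ and $\bar t=\sum a_jt_j$, then every caloric $h$ satisfies, for $t<\min t_j$,
\begin{multline}\label{eq:mono}
\frac d{dt}\int|\nabla(V-h)|^2\rho+\int|\nabla^2h|^2\rho\\
\leq4\sum_ja_j^2\tau_j^2\int|E_j|^2d\nu_j
+2\sum_ja_j^2\tau_j^2\int|E_j|^2d\nu_j+2\bar t^{\,2}\int|\Ric|^2\rho .
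\end{multline}
\end{theorem}

\begin{proof}
The harmonic mean is a $1$-homogeneous function of the $K_j$, so $\Box^*\rho=-\sum\partial_j\partial_{j'}\rho\,\langle\nabla K_j,\nabla K_{j'}\rangle$. Since $\sum\pi_j=1$ and $\nabla\log\rho=\sum\pi_j\nabla\log K_j$, this equals
\[
2\rho\Big(\sum_j\pi_j|\nabla\log K_j|^2-|\nabla\log\rho|^2\Big)=2\rho\sum_j\pi_j|\nabla\log\pi_j|^2=2\sum_jK_j|\nabla\pi_j|^2.
\]
Put $\phi=V-h$ and $S=\sum a_j\tau_jE_j$. By Bochner's formula and \eqref{eq:id},
\[
\rho\,\Box|\nabla\phi|^2=-2\rho|\nabla^2\phi|^2-4\sum_ja_j\tau_j\langle\Div(K_jE_j),\pi_j\nabla\phi\rangle.
\]
After an integration by parts,
\begin{align*}
\frac d{dt}\int|\nabla\phi|^2\rho={}&\int\big(-2|\nabla^2\phi|^2+4\langle S,\nabla^2\phi\rangle\big)\rho\\
&+\sum_j\int\big(4a_j\tau_jE_j(\nabla\pi_j,\nabla\phi)-2|\nabla\pi_j|^2|\nabla\phi|^2\big)K_j\\
\leq{}&-2\int|\nabla^2\phi-S|^2\rho+2\int|S|^2\rho+2\sum_ja_j^2\tau_j^2\int|E_j|^2K_j.
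\end{align*}
Cauchy--Schwarz gives $|S|^2\rho\leq\sum a_j^2\tau_j^2|E_j|^2K_j$. Finally $\nabla^2V=S-\bar t\,\Ric$, so
\[
2|\nabla^2\phi-S|^2=2|\nabla^2h+\bar t\,\Ric|^2\geq|\nabla^2h|^2-2\bar t^{\,2}|\Ric|^2.
\]
This proves \eqref{eq:mono}, even without the middle term on its right side.
\end{proof}

\subsection{Differences of potentials}\label{sec:diff}
In a blow-up sequence, let $t_y=0$ and $d(x_j,y)\leq1$ for $1\leq j\leq l$. Fix $T\geq100L$, write $\tau=-t$, and let $\|\cdot\|_{q,\tau}$ be the norm of $L^q(\nu_{y,\tau})$. Put
\[
p=\sum_{x\in\{y,x_1,\dots,x_l\}}\big(\W_x(1)-\W_x(2T)\big),\qquad
\mathcal R=\int_L^T\!\!\int|\Ric|^2d\nu_{y,\tau}\,d\tau.
\]
Let $V_j=\tau_jf_j-\tau f_y$, and let $h_j$ be the caloric function equal to $V_j$ at $\tau=T$. For $a\in\R^l$ put
\[
V_a=\sum a_jV_j,\qquad h_a=\sum a_jh_j,\qquad \mathcal E(a)=|a|^2p+\Big(\sum a_jt_j\Big)^2\mathcal R.
\]
For $I\subset\{1,\dots,l\}$ let $\rho_I=(K_y^{-1}+\sum_{j\in I}K_j^{-1})^{-1}$. We measure caloric functions by the Hilbert seminorm $\|h\|=\|\nabla h\|_{2,T/4}$.

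Part (1) below is a variant of the static estimates in \cite{B3,FL2}.

\begin{lemma}\label{lem:diff}
The following hold for every $a$ supported in $I$.
\begin{enumerate}
\item $\|h_j\|\leq C$ and $|t_j|\,\mathcal R\leq C\sqrt p$.
\item $\sup_{L\leq\tau\leq T}\|\nabla(V_a-h_a)\|_{3/2,\tau}^2+\int_L^T\!\int|\nabla^2h_a|^2\rho_I\,d\tau\leq C\mathcal E(a)$.
\item $\|h_a\|\leq\|\nabla h_a\|_{2,4L}+C\mathcal E(a)^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:base} and the inequalities of H\"older and Jensen, for $L\leq\tau\leq T$ and any $\phi$,
\begin{equation}\label{eq:holder}
\|\phi\|_{3/2,\tau}^2\leq C\int\phi^2\rho_I,\qquad\int\rho_I\geq c.
\end{equation}

(1) By \eqref{eq:holder} and (H1) we have $\|\nabla V_j\|_{3/2,T}\leq C$, so $\|h_j\|\leq C$ by (H3). Next, pair the identity $t_j\Ric=\tau_jE_j-\tau E_y-\nabla^2V_j$ with $\Ric$ and integrate against $d\nu_y\,d\tau$. Apply \eqref{eq:ricphi} to the last term. Each resulting term is $O(\sqrt p)$, by Cauchy--Schwarz, \eqref{eq:W} and Lemma \ref{lem:base}.

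(2) Integrate \eqref{eq:mono} from $\tau=T$, and use $\rho_I\leq K_y$ and \eqref{eq:holder}.

(3) Write $h=h_a$ and $H=\mathcal E(a)^{1/2}$. By (2) and \eqref{eq:holder} there are $\sigma_1\in[T/2,T]$ and $\sigma_2\in[2L,4L]$ with $\|\nabla^2h\|_{3/2,\sigma_\iota}\leq CH$ for $\iota=1,2$. Put $c_\iota=\|\nabla h\|_{1,\sigma_\iota}$. By (H2) and (H3),
\begin{equation}\label{eq:const}
\big\||\nabla h|-c_\iota\big\|_{3/2,\sigma_\iota}\leq CH,\qquad
\|(|\nabla h|-c_\iota)_+\|_{2,\tau}\leq CH\quad(\tau\leq\sigma_\iota/2).
\end{equation}
Let $\tilde\nu_\tau$, $\tau\geq L$, be the conjugate heat flow of probability measures whose density at $\tau=L$ is proportional to $\rho_I$. Since $\Box^*\rho_I\geq0$, its density is at most $C\rho_I\leq CK_y$. Therefore, by \eqref{eq:const} and (2),
\[
c_1\leq\|\nabla h\|_{L^2(\tilde\nu_{\sigma_1})}+CH\leq\|\nabla h\|_{L^2(\tilde\nu_L)}+CH\leq c_2+CH.
\]
It remains to note that $\|h\|\leq c_1+CH$ and $c_2\leq\|\nabla h\|_{2,4L}$.
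\end{proof}

\section{The quantitative stratification}\label{sec:strat}

We use simplified forms of the definitions in \cite[Sections 5 and 11]{B3}. Given $x\in M\times[-1,0]$ and $0<s\leq\eps\leq\frac14$, let $\iint$ denote integration against $d\nu_x\,dt$ over $\eps s^2\leq\tau_x\leq\eps^{-1}s^2$.

\begin{definition}
The point $x$ is $(\eps,s)$-\emph{selfsimilar} if $\W_x(\eps s^2)-\W_x(\eps^{-1}s^2)\leq\eps$, and $(\eps,s)$-\emph{static} if $s^2\iint|\Ric|^2\leq\eps$. It is $(m,\eps,s)$-\emph{split} if there are smooth functions $u_1,\dots,u_m$ with
\[
\iint\Big(s^{-1}|\Box u_\alpha|+s^{-2}\big|\langle\nabla u_\alpha,\nabla u_\beta\rangle-\delta_{\alpha\beta}\big|\Big)\leq\eps\qquad\text{for all }\alpha,\beta.
\]
For $m\leq0$ this condition is vacuous.
\end{definition}

\begin{definition}
The set $\mathcal S^k_{\eps,r}$ consists of the points that, for no $s\in[r,\eps]$, are both $(\eps,s)$-selfsimilar and $(k+1,\eps,s)$-split. The set $\mathcal P^k_{\eps,r}$ consists of the points of $\mathcal S^k_{\eps,r}$ that, for no $s\in[r,\eps]$, are at once $(\eps,s)$-selfsimilar, $(\eps,s)$-static and $(k-1,\eps,s)$-split.
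\end{definition}

For a caloric map $u=(u_1,\dots,u_m)$, let $G_y(\tau)$ be the matrix with entries $\int\langle\nabla u_\alpha,\nabla u_\beta\rangle\,d\nu_{y,\tau}$. It is nondecreasing in $\tau$, its trace is $D=D_y(u,\tau)$, and by (H2) and \eqref{eq:D},
\begin{equation}\label{eq:gram}
\int\big|\langle\nabla u_\alpha,\nabla u_\beta\rangle-G_y(\tau)_{\alpha\beta}\big|\,d\nu_{y,\tau}\leq C(\tau D\,\partial_\tau D)^{1/2}.
\end{equation}

Let $\mathcal H_\tau$ be the Hilbert space of caloric functions starting at time $t_y-\tau$, modulo constants, with norm $D_y(\cdot,\tau)^{1/2}$. For $\tau'<\tau$, restriction $\mathcal H_\tau\to\mathcal H_{\tau'}$ is a compact contraction. Denote the squares of its singular values by $\lambda_1(\tau,\tau')\geq\lambda_2(\tau,\tau')\geq\cdots$. Fix a power $\theta$ of $\frac14$ with $\theta\leq\eps^2$. There is $\gamma(n,\eps)\in(0,1)$ such that, for $m\leq n$,
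\begin{equation}\label{eq:gap}
\lambda_{m+1}(\tau,\theta\tau)\leq1-\gamma\quad\text{unless $y$ is $(m+1,\eps,\sqrt{\eps\tau})$-split}.
\end{equation}
To see this, apply \eqref{eq:gram} to the first $m+1$ singular vectors.

\subsection{Almost selfsimilar scales}
A point $y$ of a blow-up sequence is \emph{selfsimilar}, \emph{static} or \emph{$m$-split} if, for every fixed $\eps>0$, it has the corresponding property at $s=1$ for large $i$. A \emph{splitting map} at $y$ is a caloric map $u$, defined from a time $t_y-T_i$ onward with $T_i\to\infty$, such that $G_y(\tau)\to\Id$ for every fixed $\tau>0$. These notions are unaffected by bounded changes of scale.

Convergence in $L^q(\nu_y)$ or in $\nu_y$-measure will refer to $d\nu_y\,dt$ on compact intervals of $\tau_y>0$. By \eqref{eq:gram} and (H3), a splitting map satisfies $\langle\nabla u_\alpha,\nabla u_\beta\rangle\to\delta_{\alpha\beta}$ in $L^q(\nu_y)$ for all $q<\infty$. In particular $y$ is then $m$-split.

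We need two consequences of Bamler's structure theory.

\begin{theorem}[Bamler]\label{thm:bamler}
Let $y$ be selfsimilar.
\begin{enumerate}
\item $w_y-\W_y(1)\to0$ in $L^1(\nu_y)$.
\item If $y$ is $m$-split and $m\geq n-3$, then along a subsequence the flows and the measures $\nu_y$ converge smoothly, for $t<t_y$, to a complete shrinking soliton with its soliton probability measure. Either the limit is Euclidean, $y$ is $n$-split and $r_{\Rm}(y)\to\infty$; or the limit is a finite quotient of $\mathbb S^{n'}\times\R^{n-n'}$ with $2\leq n'\leq n-m$, and $\tau_yR\to n'/2$ in $\nu_y$-measure.
\end{enumerate}
\end{theorem}

Indeed, the Nash entropy $\tau^{-1}\int_0^\tau\W_y$ is asymptotically constant, so (1) is \cite[Proposition 7.1]{B3}. For (2), take an $\mathbb F$-limit \cite{B2}. It is a metric soliton whose slices are singular in codimension at least four, and the convergence is smooth on the regular part \cite[Theorems 2.4, 2.5 and 2.18]{B3}. It splits off $\R^m$ \cite[Section 12 and Theorem 15.50]{B3}, so it has no singular points. The other factor is a complete shrinker of dimension at most three, and these are classified; see \cite{CCZ}. If the limit is Euclidean, the Nash entropy tends to zero and \cite[Theorem 10.2]{B1} gives $r_{\Rm}(y)\to\infty$.

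\begin{lemma}[Propagation]\label{lem:prop}
Let $y$ be selfsimilar.
\begin{enumerate}
\item If $\int_a^b\!\int|\Ric|^2d\nu_{y,\tau}d\tau\to0$ for one pair $0<a<b$, then $y$ is static.
\item Let $u$ be caloric and $D=D_y(u,\cdot)$. If $D(6b)\leq C$ and $D(6b)-D(b)\to0$, then $D(6b)-D(\sigma)\to0$ for every $\sigma\in(0,b)$. If $u$ is a splitting map at $y$, then
\begin{equation}\label{eq:eigen}
2\tau_y\langle\nabla f_y,\nabla u\rangle-(u-u(y))\to0\quad\text{in }L^2(\nu_y).
\end{equation}
\item Let $u$ be a splitting map at $y$ and let $d(x,y)\leq2$. Then $G_x(\tau)\to\Id$ for $\tau>5L$. If $x$ is selfsimilar, then $u$ is a splitting map at $x$, and $x$ is static whenever $y$ is.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By (H1),
\[
\frac d{d\tau}\Big(\tau\int R\,d\nu_y\Big)=\int(R-2\tau|\Ric|^2)\,d\nu_y=2\tau\int\langle\Ric,\nabla^2f_y-E_y\rangle\,d\nu_y.
\]
This tends to zero in $L^1_{loc}(d\tau)$, by \eqref{eq:ricphi} and (H5). Hence $\tau\int R\,d\nu_y\to0$, first on $[a,b]$ and then for all $\tau$. Now use (H1) again.

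(2) Put $\Delta_f=\Delta-\langle\nabla f_y,\nabla\,\cdot\,\rangle$. The weighted Bochner formula reads
\[
\int(\Delta_fu)^2d\nu_y=\tfrac12D'+\frac D{2\tau}+\int E_y(\nabla u,\nabla u)\,d\nu_y.
\]
Together with \eqref{eq:D} it gives
\begin{multline*}
\int\big(2\tau\Delta_fu+u-u(y)\big)^2d\nu_{y,\tau}+2\int_0^\tau(D(\tau)-D(\sigma))\,d\sigma\\
=2\tau^2D'(\tau)+4\tau^2\int E_y(\nabla u,\nabla u)\,d\nu_{y,\tau}.
\end{multline*}
By (H3), $\nabla u$ is bounded in $L^4(\nu_{y,\tau})$ for $\tau\leq2b$. So the integral of the right side over $[b,2b]$ tends to zero. The second term on the left is at least $2\sigma(D(b)-D(\sigma))$, which proves the first claim. For a splitting map $b$ is arbitrary and $\Delta u\to0$ in $L^2(\nu_y)$, so the first term gives \eqref{eq:eigen}.

(3) By Lemma \ref{lem:base} at scale $2$, we have $\langle\nabla u_\alpha,\nabla u_\beta\rangle\to\delta_{\alpha\beta}$ in $L^1(\nu_x)$ where $\tau_y\geq4L$. If $y$ is static, the same lemma gives $\Ric\to0$ in $L^2(\nu_x)$ there. The claims follow from the monotonicity of $G_x$ and from (1) and (2).
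\end{proof}

The next lemma is a version of the cone splitting principle; compare \cite[Section 10]{B3}.

\begin{lemma}[Cone splitting]\label{lem:cone}
Let $y$ be selfsimilar, and let $Z\subset\bar B(y,1)$ be sets such that every sequence $z\in Z$ is selfsimilar. Let $\eta>0$. Suppose that, for every fixed $s\in(0,1)$, $Z$ cannot be covered by fewer than $\eta s^{-k}$ balls of radius $s$ centered in $Z$. Then, along a subsequence, either $y$ has a splitting map with $k$ components, or $y$ is static and has one with $(k-2)_+$ components. If $Z\subset M_{t_y}$, the first alternative holds.
\end{lemma}

\begin{proof}
Assume that $t_y=0$ and that $\sup_Z|t_z|$ converges. If the limit is zero, put $m=k$. Otherwise $y$ is static by Lemmata \ref{lem:diff}(1) and \ref{lem:prop}(1), and we put $m=(k-2)_+$. We may assume $m\geq1$. Fix $T\geq100L$ and define $V_z,h_z$ for $z\in Z$ as in Section \ref{sec:diff}. We claim that, uniformly in $z,z'\in Z$,
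\begin{equation}\label{eq:embed}
d(z,z')\leq C\big(\|h_z-h_{z'}\|+|t_z-t_{z'}|^{1/2}\big)+o(1).
\end{equation}

Put $V=V_z-V_{z'}$, $h=h_z-h_{z'}$, $\bar t=t_z-t_{z'}$, $\sigma=\min(\tau_z,\tau_{z'})$ and $\rho=(K_z^{-1}+K_{z'}^{-1})^{-1}$. Consider times $t\geq-L$ at which $\sigma$ exceeds an arbitrary fixed positive number. By monotonicity, Lemma \ref{lem:base} and (H3), $\int|\nabla h|^2d\nu_z\leq C\|\nabla h\|_{4,L}^2\leq C\|h\|^2$. Integrating \eqref{eq:mono}, and bounding its Ricci term by (H1), we get
\[
\int|\nabla V|^2\rho\leq C\|h\|^2+C\bar t^{\,2}/\sigma+o(1).
\]
Now $\Box^*\rho\leq\rho|\nabla(f_z-f_{z'})|^2$ and $\tau_z\nabla(f_z-f_{z'})=\nabla V-\bar t\,\nabla f_{z'}$. Hence, again by (H1),
\[
-\frac d{dt}\int\rho=\int\Box^*\rho\leq C\,\frac{\|h\|^2+o(1)}{\sigma^2}+C\,\frac{\bar t^{\,2}}{\sigma^3}.
\]
At $t=-L$ we have $\int\rho\geq c$. So $\int\rho\geq c/2$ as long as $\sigma\geq C(\|h\|^2+|\bar t|)$. At such a time $\int\min(K_z,K_{z'})\geq c/2$. By (H4), the centers of $\nu_z$ and $\nu_{z'}$ are then at most $C\sqrt\sigma$ apart, and $d(z,z')\leq C\sqrt\sigma$. This proves \eqref{eq:embed}, which is trivial if there is no such time.

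The $h_z$ are bounded. If they all lay within $o(1)$ of a subspace of dimension $m-1$, then by \eqref{eq:embed} we could cover $Z$ by $Cs^{1-k}$ balls of radius $s$. For small $s$ this contradicts the hypothesis. So, along a subsequence, there are $m$ points of $Z$ and $m$ orthonormal combinations $h_a$ of their functions $h_z$, with bounded coefficients. By Lemma \ref{lem:diff}(1), $\mathcal E(a)\to0$ for all bounded $a$. Lemmata \ref{lem:diff}(3) and \ref{lem:prop}(2) then give $G_y(\tau)\to\Id$ for $0<\tau\leq T/4$. Let $T\to\infty$ and take a diagonal subsequence.
\end{proof}

\subsection{Admissible families}
Fix $\eps$ and $0\leq k\leq n-2$. A finite set $X\subset M\times[-1,0]$ with radii $r_x\in(0,\eps]$ is \emph{admissible} if $d(x,x')\geq\max(r_x,r_{x'})$ for $x\neq x'$, and one of the following holds for all $x\in X$:
\begin{enumerate}
\item[(a)] $X$ lies in one time-slice, the radii are equal, and $x\in\mathcal S^k_{\eps,r_x}$;
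\item[(b)] $k\geq n-3$, the radii are equal, and $x\in\mathcal P^k_{\eps,r_x}$;
\item[(c)] $k\geq n-3$, $X$ lies in one time-slice, $r_x\leq r_{\Rm}(x)$, and $x\in\mathcal S^k_{\eps,r_x}$.
\end{enumerate}
We fix one of these cases for the rest of the section.

Consider admissible families in a blow-up sequence, and a selfsimilar $y\in X$ with $r_y\to0$. Let $u$ be a splitting map at $y$ with $m$ components.
\begin{itemize}
\item If $m=k$, we call $y$ \emph{horizontal}, and put $\Lambda=\R^k$ and $\Psi=u$.
\item If we are in case (b), $y$ is static and $m=(k-2)_+$, we call $y$ \emph{vertical}, and put $\Lambda=\R^m\times\R$ and $\Psi=(u,t)$. The definition of $\mathcal P^k$ then forces $k\geq2$.
\end{itemize}
In the vertical case, distances in $\Lambda$ are measured by $|(v,t)|=\max(|v|,|t|^{1/2})$ and dilations are parabolic. In both cases balls of radius $s$ in $\Lambda$ have volume $cs^k$. By admissibility and \eqref{eq:gap},
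\begin{equation}\label{eq:gap2}
\lambda_{m+1}(\tau,\theta\tau)\leq1-\gamma\quad\text{for every fixed }\tau>0.
\end{equation}
In case (b), a horizontal point is not $(\eps,1)$-static.

We first show that $\Psi$ separates $y$ from the other points of $X$, whether or not they are selfsimilar. This is a form of dimension reduction. Step 1 is related to Bamler's distance expansion bound \cite[Section 9]{B3}.

\begin{lemma}[Separation]\label{lem:sep}
There is $c_1=c_1(n,Y,\eps)>0$ such that, if $y$ is horizontal or vertical and $x\in X$ has $d(x,y)=1$, then $|\Psi(x)-\Psi(y)|\geq c_1$ for large $i$.
\end{lemma}

\begin{proof}
Normalize $t_y=0$ and $u(y)=0$, and write $\tau=-t$. By a diagonal argument it suffices to exclude $\Psi(x)\to0$. Pass to a subsequence along which $t_x$ converges and the monotone functions $\W_x$ converge pointwise. Then $x$ is $(\eps,s)$-selfsimilar for every sufficiently small fixed $s$. Put $t_*=\min(\lim t_x,0)$.

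\emph{Step 1: on $t<t_*$, convergence in $\nu_y$-measure implies convergence in $\nu_x$-measure.}
For $t\leq-L$ this follows from Lemma \ref{lem:base}. Let $q=\tau(f_y-\W_y(1))$, so that $q\geq-C\tau$. We have $\tau(|\nabla f_y|^2+R)-f_y=2\tau\tr E_y-w_y$. By \eqref{eq:id}, Theorem \ref{thm:bamler}(1) and \eqref{eq:eigen}, the functions
\begin{equation}\label{eq:q}
\Box q+\tfrac n2,\qquad|\nabla q|^2+\tau^2R-q,\qquad\langle\nabla q,\nabla u\rangle-\tfrac12u
\end{equation}
tend to zero in $L^1(\nu_y)$. Fix $A\geq1$. On compact intervals of $t<t_*$, the kernel $K_x$ is bounded above, and $K_y$ is bounded below on $\{q\leq2A\}$. So on this set the convergence also holds in $L^1(\nu_x)$.

Let $h=\Phi(q)$, where $\Phi(q)=q$ for $q\leq A$, $\Phi$ is constant for $q\geq2A$, $0\leq\Phi'\leq1$ and $|\Phi''|\leq2/A$. Then $\Box h=\Phi'\Box q-\Phi''|\nabla q|^2$ satisfies
\begin{equation}\label{eq:boxh}
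|\Box h|\leq\tfrac n2+4\quad\text{up to an error tending to zero in }L^1(\nu_x).
\end{equation}
At $t=-L$, Lemma \ref{lem:base} and (H5) give $\int h\,d\nu_x\leq\int q\,d\nu_x\leq C$. Hence, for $-L\leq t<t_*$, we have $\int h\,d\nu_x\leq C+o(1)$ and $\nu_x(\{q>A\})\leq C/A+o(1)$, with $C$ independent of $A$ and $t$. This proves Step 1.

The integral of the subsolution $|\nabla u|^4$ against $\nu_x$ is bounded, so $u$ is a splitting map at $x$. By (H5), $R$ is bounded in $L^2(\nu_x)$. Thus, if $y$ is static, then $\int R\,d\nu_x\to0$ for $t<t_*$.

\emph{Step 2: $t_x\to0$ and $r_x\to0$.}
This needs proof only when $y$ is horizontal in case (b) or (c). Then $k\geq n-3$, and $y$ is not $n$-split along any subsequence. By Theorem \ref{thm:bamler}(2) and Step 1 we may assume that $\tau R\to n'/2\geq1$ in $\nu_x$-measure on $t<t_*$. Hence $\int R\,d\nu_x\to n'/(2\tau)$ there.

In case (c) we have $t_x=0$. If $r_{\Rm}(x)\geq c$ along a subsequence, then by \eqref{eq:chi} we have $R\leq C$ on half of the mass of $\nu_{x,\tau}$, for all small $\tau$. This is impossible, so $r_x\leq r_{\Rm}(x)\to0$.

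In case (b) we have $r_x=r_y\to0$. The bound $\int R\,d\nu_x\leq n/(2\tau_x)$ excludes $\lim t_x>0$. If $\lim t_x<0$, then (H1) gives $\int_\sigma^1\!\int|\Ric|^2d\nu_x\,d\tau_x\leq C+o(1)$, with $C$ independent of $\sigma>0$. So, for small fixed $s$, the point $x$ is $(\eps,s)$-static, $(\eps,s)$-selfsimilar and $(k,\eps,s)$-split. This contradicts $x\in\mathcal P^k_{\eps,r_x}$.

\emph{Step 3: one more splitting function.}
Now $t_*=0$, and $x$ is static if $y$ is vertical. Fix $A$ so large that $\nu_x(\{q\leq A/2\})\geq\frac12$ at each fixed $\tau\in(0,1]$. By \eqref{eq:boxh}, along a subsequence $\int h\,d\nu_x$ converges to a Lipschitz function of $\tau\in(0,1]$. Let $q_0\geq0$ be its limit at $\tau=0$. By \eqref{eq:q}, $|\nabla h|^2\leq2A$ up to an error tending to zero in $L^1(\nu_x)$. Using (H1), (H2), \eqref{eq:D} and $u(x)\to0$, we obtain for fixed $0<a<b\leq1$
\begin{equation}\label{eq:conc}
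\int_a^b\!\!\int\big(|h-q_0|^2+|u|^2+\tau^2|R|\big)\,d\nu_x\,d\tau\leq Cb^2+o(1),
\end{equation}
with $C$ independent of $a$ and $b$. In particular $q_0\leq A/2$, and therefore $|\Phi'(q)^2q-q_0|\leq C|h-q_0|$.

Suppose that $q_0=0$. Then at some $\tau\in[b/2,b]$ we have $q\leq C\sqrt b$ on half of the mass of $\nu_x$. By (H4) this set lies within $Cb^{1/4}$ of a center of $\nu_y$, and so $d(x,y)\leq Cb^{1/4}$. This is false for small $b$. Hence $q_0>0$.

For small fixed $s$, \eqref{eq:q}, \eqref{eq:boxh} and \eqref{eq:conc} now give
\[
\iint|\Box h|\leq Cs^2,\qquad\iint\Big(\big||\nabla h|^2-q_0\big|+|\langle\nabla h,\nabla u\rangle|\Big)\leq Cs^3,
\]
with $C$ independent of $s$. So the map $(u,h/\sqrt{q_0})$ shows that $x$ is $(m+1,\eps,s)$-split. Since $x$ is $(\eps,s)$-selfsimilar, and static in the vertical case, this contradicts admissibility.
\end{proof}

\subsection{Sharp splitting}
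We say that $b_1,\dots,b_l\in\Lambda$ \emph{surround the origin} if, for every $\xi\neq0$, the $b_j$ with $\langle b_j,\xi\rangle>0$ span $\Lambda$. By compactness of the unit sphere this is an open condition. It holds for any sufficiently fine net in that sphere.

\begin{lemma}[Sharp splitting]\label{lem:sharp}
Let $y$ be horizontal or vertical, with $m\geq1$. Let $x_1,\dots,x_l\in X\cap\bar B(y,1)$ be selfsimilar, and suppose that $\Psi(x_j)-\Psi(y)\to b_j$, where the $b_j$ surround the origin. Define $p$ as in Section \ref{sec:diff}, with $T=100L\theta^{-2}$. Then
\[
1-\lambda_m(7L\theta^{-2},7L)=O(p).
\]
\end{lemma}

\begin{proof}
We use the notation of Section \ref{sec:diff}. If $y$ is horizontal, then
\begin{equation}\label{eq:times}
t_j=O(\sqrt p).
\end{equation}
Indeed, $t_j=0$ in cases (a) and (c). In case (b) we have $\mathcal R\geq c$ by Lemma \ref{lem:prop}(1), and Lemma \ref{lem:diff}(1) applies. Call $a\in\R^l$ \emph{balanced} if $y$ is horizontal or $\sum a_jt_j=0$. Balanced vectors satisfy $\mathcal E(a)\leq C|a|^2p$.

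\emph{Step 1: linear relations.}
Let $U\subset\mathcal H_{T/4}$ be spanned by the first $m$ singular vectors of the restriction to $\mathcal H_{\theta T/4}$, and let $\Pi$ be the orthogonal projection onto $U$. By \eqref{eq:gap2}, $\|u_\alpha-\Pi u_\alpha\|\to0$. So the $\Pi u_\alpha$ form an asymptotically orthonormal basis of $U$. Define $\tilde b_j\in\Lambda$ to have components $-2\langle h_j,\Pi u_\alpha\rangle$, followed by $t_j$ in the vertical case.

We claim that $\tilde b_j\to b_j$. Since $\nabla^2u\to0$ in $L^2(\nu_y)$ and $\|h_j\|\leq C$, \eqref{eq:D} shows that $\int\langle\nabla h_j,\nabla u_\alpha\rangle\,d\nu_{y,\tau}$ is constant on $[L,T/4]$ up to $o(1)$. By Lemma \ref{lem:diff} we may replace $h_j$ by $V_j$ in this integral, with an error $o(1)$. Finally, \eqref{eq:eigen} at $y$ and at $x_j$, together with Lemma \ref{lem:base}, gives
\[
2\langle\nabla V_j,\nabla u\rangle+u(x_j)-u(y)\to0\quad\text{in $L^1(\nu_y)$ on }[L,T/4].
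\]
This proves the claim.

Put $\tilde b(a)=\sum a_j\tilde b_j$. If $\tilde b(a)=0$, then $a$ is balanced and $\Pi h_a=0$. Since $\theta T/4\geq4L$, Lemma \ref{lem:diff}(3) and \eqref{eq:gap2} give $\|h_a\|\leq\sqrt{1-\gamma}\,\|h_a\|+C|a|\sqrt p$. With Lemma \ref{lem:diff}(2) we conclude that
\begin{equation}\label{eq:kernel}
\|h_a\|+\|\nabla V_a\|_{3/2,L}\leq C|a|\sqrt p\qquad\text{for }a\in\ker\tilde b.
\end{equation}

\emph{Step 2: domination of the kernel.}
Let $\mathcal I$ be the family of index sets $I$ for which $(b_j)_{j\in I}$ is a basis of $\Lambda$. We claim that there is $\Omega\subset M_{-L}$ with
\begin{equation}\label{eq:dom}
\nu_{y,L}(\Omega)\leq C\sqrt p,\qquad K_y\leq C\sum_{I\in\mathcal I}\rho_I\quad\text{on }M_{-L}\setminus\Omega.
\end{equation}

By (H5) and Lemma \ref{lem:base}, $f_y$ and the $V_j$ are bounded in $L^1(\nu_{y,L})$. Apply \eqref{eq:kernel}, (H2) and Markov's inequality to an orthonormal basis of $\ker\tilde b$. Outside a set $\Omega$ of measure $O(\sqrt p)$ we obtain $|V_a|\leq C|a|$ for all $a\in\ker\tilde b$. In the horizontal case, \eqref{eq:times} allows us to enlarge $\Omega$ so that also $|t_jf_y|\leq1$ outside it. In the vertical case, $\sum a_jt_j=0$ on $\ker\tilde b$.

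Now fix a point outside $\Omega$. In both cases, the vector in $\R^l$ with entries $\tau_j(f_j-f_y)=V_j-t_jf_y$ has bounded projection onto $\ker\tilde b$. So it lies within bounded distance of the image of the transpose of $\tilde b$. That is, there is $\xi\in\Lambda$, depending on the point, with
\[
\tau_j(f_j-f_y)\leq C-\langle\tilde b_j,\xi\rangle\qquad\text{for all }j.
\]
The $b_j$ surround the origin and $\tilde b_j\to b_j$. So for large $i$ and every $\xi$ there is $I\in\mathcal I$ with $\langle\tilde b_j,\xi\rangle\geq0$ for all $j\in I$. For these $j$ we have $K_j\geq cK_y$, and hence $\rho_I\geq cK_y$. This proves \eqref{eq:dom}.

\emph{Step 3: the Hessian estimate.}
Let $v$ be a unit vector in $\R^m\subset\Lambda$. For $I\in\mathcal I$, let $a^I$ be the vector supported in $I$ with $\tilde b(a^I)=v$. It is bounded, balanced and linear in $v$. Fix $I_0\in\mathcal I$ and put $h=h_{a^{I_0}}$. Then $\frac13\leq\|h\|\leq C$, and $\|\nabla h\|_{2,4L}\geq\frac14$ by Lemma \ref{lem:diff}(3).

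By \eqref{eq:kernel}, $\|h-h_{a^I}\|^2\leq Cp$ for every $I\in\mathcal I$. Apply \eqref{eq:D} to this difference and Lemma \ref{lem:diff}(2) to $h_{a^I}$. Since $\rho_I\leq K_y$, we get
\begin{equation}\label{eq:allI}
\int_L^{T/4}\!\!\int|\nabla^2h|^2\rho_I\,d\tau\leq Cp\qquad\text{for all }I\in\mathcal I.
\end{equation}

Let $\tau'=7L$ and $\tau''=7L\theta^{-2}\leq T/12$. Let $F\geq0$ vanish at $\tau=\tau''$, solve $\Box F=2|\nabla^2h|^2$ for $\tau'\leq\tau\leq\tau''$, and be caloric afterwards. For $\tau\leq\tau'$,
\[
\|F\|_{1,\tau}=D_y(h,\tau'')-D_y(h,\tau')=:\mathfrak d.
\]
Since $\Box^*\rho_I\geq0$, \eqref{eq:allI} gives $\int F\rho_I\leq Cp$ at $\tau=L$. The function $F+|\nabla h|^2$ is caloric on $[\tau',\tau'']$, so (H3) gives $\|F\|_{2,\tau'}\leq\|\nabla h\|_{4,\tau''}^2\leq C$. By (H3) and H\"older's inequality,
\[
\|F\|_{2,L}\leq\|F\|_{8/7,\tau'}\leq\|F\|_{1,\tau'}^{3/4}\|F\|_{2,\tau'}^{1/4}\leq C\mathfrak d^{3/4}.
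\]
Now \eqref{eq:dom} yields
\[
\mathfrak d\leq C\sum_{I\in\mathcal I}\int_{M_{-L}}F\rho_I+\nu_{y,L}(\Omega)^{1/2}\|F\|_{2,L}\leq Cp+Cp^{1/4}\mathfrak d^{3/4},
\]
so $\mathfrak d\leq Cp$. Thus $D_y(h,\tau')\geq(1-Cp)D_y(h,\tau'')$ on an $m$-dimensional subspace of $\mathcal H_{\tau''}$, and the lemma follows from the min-max principle.
\end{proof}

\subsection{Covering lemma}
The proof of the next lemma combines induction on the entropy, as in \cite{NV}, a stopping time for the density, as in \cite{Le}, and a nondegeneration argument of the kind used in \cite{CJN,G2,FL2}.

\begin{lemma}[Covering lemma]\label{lem:cover}
Every admissible family of diameter at most $\frac12$, in a flow of $\mathcal C(n,Y)$, satisfies $\sum_{x\in X}r_x^k\leq C(n,Y,\eps)$.
\end{lemma}

\begin{proof}
We will often use that a statement valid along a subsequence of every sequence of choices of points and scales is valid uniformly over all choices.

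\emph{Step 1: an extremal ball.}
Let $N(W)$ be the supremum of $\bar r^{-k}\sum r_x^k$ over all flows, all $\bar r\leq\frac12$, and all admissible families whose diameter and radii are at most $\bar r$ and whose points satisfy $\W_x(\bar r^2)\geq W$. The function $N$ is nonincreasing and vanishes for $W>0$. We must show that $N(-Y)<\infty$. If this fails, there is $W$ such that $N(W-\delta)=\infty$ and $N(W+\delta)<\infty$ for every $\delta>0$.

Let $\delta=\delta_i\to0$. Given a family that competes for $N(W-\delta)$, let
\[
\Theta=\max\Big\{r^{-k}\sum_{x'\in X\cap\bar B(x,r)}r_{x'}^k\ :\ x\in X,\ r_x\leq r\leq\delta\bar r\Big\}.
\]
By doubling, we can choose the family so that $\Theta$ is as large as we wish in terms of $\delta$ and $N(W+\delta)$. Replace $X$ by its intersection with a ball attaining $\Theta$, and rescale that ball to radius $1$. This gives a blow-up sequence in which the diameter and radii of $X$ are at most $2$, and $\W_x(\delta^{-2})\geq W-\delta$ on $X$. Let $\mu$ be the probability measure on $X$ with $\mu(\{x\})=r_x^k/\Theta$. Then
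\begin{equation}\label{eq:upper}
\mu(\bar B(x,r))\leq r^k\qquad\text{for }x\in X,\ r\geq r_x.
\end{equation}

Call $z\in X$ \emph{pinched at scale $r$} if $r_z\leq\delta r$ and $\W_z(\delta^2r^2)<W+\delta$. Then $\W_z$ varies by at most $2\delta$ on $[\delta^2r^2,\delta^{-2}]$, and $z$ is also pinched at all larger scales. For $x\in X$ and $r_x\leq r\leq\delta^{-1}$,
\begin{equation}\label{eq:unpinched}
\mu\big(\{z\in\bar B(x,r):z\text{ is not pinched at scale }r\}\big)\leq\delta r^k.
\end{equation}
Indeed, at most $C(\delta)$ points of the ball have $r_z>\delta r$, and all its points have $r_z\leq r$. The remaining points in question fall into $C(\delta)$ families of diameter at most $\delta r$ which compete for $N(W+\delta)$. So the left side is at most $C(\delta)(1+N(W+\delta))r^k/\Theta$.

\emph{Step 2: stopping radii and a chart.}
Let $\eta<3^{-k}$ be a positive constant, to be fixed in Step 3. For $x\in X$ let $\ell_x$ be the largest $r\in[r_x,3]$ with $\mu(B(x,r))\leq\eta r^k$. It exists because $\mu(B(x,r_x))=r_x^k/\Theta$. We have $\ell_x\leq2$ and
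\begin{equation}\label{eq:lower}
\mu(\bar B(x,r))\geq\eta r^k\qquad\text{for }\ell_x\leq r\leq2.
\end{equation}
By \eqref{eq:unpinched} we can choose $\hat x\in X\cap\bar B(x,\ell_x)$ pinched at scale $\ell_x$.

For $r\in[\ell_x,2]$, let $Z$ be the set of points of $X\cap\bar B(x,r)$ pinched at scale $r$. By \eqref{eq:upper}--\eqref{eq:lower}, Lemma \ref{lem:cone} applies to $\hat x$ and $Z$ at scale $2r$. So, along subsequences, $\hat x$ is horizontal or vertical at scale $r$. In case (b), the quantity $r^2\iint|\Ric|^2$ at $\hat x$ and scale $r$ is accordingly greater than $\eps$ or $o(1)$. It is continuous in $r$, and at $r=2$ the alternative is the same for all $x$, by Lemma \ref{lem:prop}(3). After passing to a subsequence, the type is therefore the same for all $x$ and $r$. This fixes $m$ and $\Lambda$.

Choose a splitting map $u$ with $m$ components at one of the points $\hat x$, at scale $1$, and let $\Psi$ be the associated map. By Lemma \ref{lem:prop}(3), $u$ is a splitting map at every $\hat x$, and $D_x(u,4L)\leq m+1$ for all $x\in X$. If $x,x'\in X$ and $r=d(x,x')$, then Lemma \ref{lem:base} at scale $r$ and \eqref{eq:D} give
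\[
|u(x')-u(x)|=\Big|\int(u-u(x))\frac{K_{x'}}{K_x}\,d\nu_{x,Lr^2}\Big|\leq C(n,Y)\,r.
\]
So we may fix $C_0=C_0(n,Y,\eps)\geq\max(1,c_1^{-1})$ such that $\Psi$ is $C_0$-Lipschitz on $X$. Put
\[
s_j=2\theta^{j/2},\qquad\bar s_j=2C_0s_j,\qquad\bar\tau_j=7L\theta^{-2}\bar s_j^2,\qquad e_j(x)=1-\lambda_m(\bar\tau_j,\bar\tau_{j+2}),
\]
where the singular values are taken at $\hat x$, and $e_j=0$ if $m=0$. Let $\omega$ be the largest of the following numbers, as $x$ ranges over $X$:
\[
\delta,\qquad|D_{\hat x}(u,\tau)-m|\ \ (4\leq\tau\leq\bar\tau_0),\qquad e_j(x)\ \ (j\geq0,\ \bar\tau_j\geq\ell_x^2).
\]
By what we have just shown, $\omega\to0$.

Let $\sigma_x$ be the smallest $r\in[\ell_x,2]$ with $D_{\hat x}(u,r^2)\geq m-\sqrt\omega$. For $r\in[\sigma_x,2]$ and fixed $b\geq1$ we have $G_{\hat x}(r^2)\leq G_{\hat x}(br^2)\leq G_{\hat x}(4b)\to\Id$, and the first matrix has trace at least $m-o(1)$. By Lemma \ref{lem:prop}(2), $u/r$ is thus a splitting map at $\hat x$ at scale $r$. Lemma \ref{lem:sep} gives
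\begin{equation}\label{eq:bilip}
d(\hat x,x')\leq\max\{\sigma_x,\ C_0|\Psi(\hat x)-\Psi(x')|\}\qquad\text{for all }x,x'\in X.
\end{equation}

Let $X'=\{x\in X:\sigma_x=\ell_x\}$. We will reach a contradiction by showing that $\mu(X')\leq\frac12$ and $\mu(X\setminus X')\to0$.

\emph{Step 3: $\mu(X')\leq\frac12$.}
Select points of $X'$ greedily, in order of decreasing $\ell_x$. We obtain $X''\subset X'$ such that the balls $B(x,\ell_x)$, $x\in X''$, cover $X'$, and $d(x,x')\geq\max(\ell_x,\ell_{x'})$ for distinct $x,x'\in X''$. Consider the balls in $\Lambda$ with centers $\Psi(x)$ and radii $\ell_x/(8C_0)$. Suppose that those of $x$ and $x'$ meet, where $\ell_{x'}\leq\ell_x$. Then $|\Psi(x)-\Psi(\hat x')|\leq\ell_x/(4C_0)+C_0\ell_{x'}$, and \eqref{eq:bilip} gives
\[
\ell_x\leq d(x,x')\leq\tfrac14\ell_x+2C_0^2\ell_{x'}.
\]
So $\ell_x$, $\ell_{x'}$ and $d(x,x')$ are comparable. By doubling, the balls have bounded overlap. They lie in one ball of radius $3C_0$, so $\sum_{X''}\ell_x^k\leq C_1(n,Y,\eps)$. Hence $\mu(X')\leq C_1\eta$. The constant $C_1$ does not depend on $\eta$, and we fix $\eta\leq1/(2C_1)$.

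If $m=0$, then $X'=X$ and the proof is complete. Assume from now on that $m\geq1$.

\emph{Step 4: most scales are good.}
Fix unit vectors $b_1^0,\dots,b_l^0\in\Lambda$ and $\varsigma\in(0,1)$ such that any points $b_1,\dots,b_l$ within distance $\varsigma$ of them surround the origin. Let $\bar\mu=\Psi_*\mu$. By \eqref{eq:upper}, \eqref{eq:lower} and \eqref{eq:bilip},
\begin{equation}\label{eq:push}
\bar\mu(\bar B(\Psi(\hat x),s))\leq(C_0s)^k\ \ (s\geq\sigma_x),\qquad
\bar\mu(\bar B(\Psi(\hat x),\bar s_j))\geq\eta s_j^k\ \ (2\geq s_j\geq\sigma_x).
\end{equation}
Let $j\geq0$ and $s_j\geq\sigma_x$. Call $j$ \emph{good} for $x$ if every ball of radius $\varsigma s_j$ centered in $\bar B(\Psi(\hat x),s_j)$ has $\bar\mu$-measure at least $\eta's_j^k$. Otherwise call it \emph{bad}. We claim that, for a small constant $\eta'>0$,
\begin{equation}\label{eq:carleson}
\int\#\{j:\ j\text{ is bad for }x\}\,d\mu(x)\leq C.
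\end{equation}

Let $\mathcal Q_j$, $j\geq-j_0$, be the nested grids of cubes of side $s_j$ in $\Lambda$; the side in the time direction, if there is one, is $s_j^2$. Translate all grids by one random vector, uniformly distributed in a cube of $\mathcal Q_{-j_0}$. By Cauchy--Schwarz,
\[
\Sigma_j=\sum_{Q\in\mathcal Q_j}\big(\bar\mu(Q)|Q|\big)^{1/2}
\]
is nonincreasing in $j$, and $\Sigma_{-j_0}\leq C$.

Let $j$ be bad for $x$. If the constant $j_0$ is large, then with probability at least $\frac12$ the ball $\bar B(\Psi(\hat x),\bar s_j)$ lies in a single cube $Q\in\mathcal Q_{j-j_0}$. This cube contains $\Psi(x)$, and $c\leq\bar\mu(Q)/|Q|\leq C$ by \eqref{eq:push}. It also contains a cube of $\mathcal Q_{j+j_0}$ of density at most $C\eta'$, which is less than half the density of $Q$ when $\eta'$ is small. By strict concavity of the square root, such a cube $Q$ contributes at least $c(\bar\mu(Q)|Q|)^{1/2}\geq c\bar\mu(Q)$ to $\Sigma_{j-j_0}-\Sigma_{j+j_0}$. Therefore
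\[
\mu(\{x:j\text{ is bad for }x\})\leq C\,\mathbb E\,(\Sigma_{j-j_0}-\Sigma_{j+j_0}).
\]
Summing over $j$ proves \eqref{eq:carleson}.

\emph{Step 5: summing the errors.}
With $T$ as in Lemma \ref{lem:sharp}, put $p_j(z)=\W_z(\bar s_j^2)-\W_z(2T\bar s_j^2)$ if $z$ is pinched at scale $\bar s_j$, and $p_j(z)=0$ otherwise. Then $\sum_jp_j(z)\leq C\delta$ for every $z$.

Let $j$ be good for $x$. Dilate the $\varsigma$-balls around $b_1^0,\dots,b_l^0$ by $s_j$, and translate them by $\Psi(\hat x)$. By \eqref{eq:bilip}, their preimages in $X$ lie in $\bar B(\hat x,\bar s_j)$. By \eqref{eq:unpinched}, the points of each preimage that are pinched at scale $\bar s_j$ have measure at least $\eta's_j^k/2$. Among them choose one that minimizes $p_j$. Lemma \ref{lem:sharp}, applied to $\hat x$ and these $l$ points at scale $\bar s_j$, gives
\[
e_j(x)\leq Cp_j(\hat x)+Cs_j^{-k}\int_{\bar B(x,2\bar s_j)}p_j\,d\mu.
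\]
Integrate over the points $x$ for which $j$ is good, using Fubini's theorem and \eqref{eq:upper}, and sum over $j$. The result is at most $C\delta$.

For bad $j$, and for the boundedly many $j$ with $s_j<\sigma_x\leq\bar\tau_j^{1/2}$, we use $e_j(x)\leq\omega$. Let $J(x)$ be the last index with $\bar\tau_j\geq\sigma_x^2$. By \eqref{eq:carleson},
\begin{equation}\label{eq:sum}
\int\sum_{j=0}^{J(x)}e_j(x)\,d\mu(x)\leq C\omega.
\end{equation}

\emph{Step 6: nondegeneration.}
Fix $x$ and $j\leq J(x)$. Let $P_j:\mathcal H_{\bar\tau_j}\to\mathcal H_{\bar\tau_{j+1}}$ be the restriction at $\hat x$, and let $U_j$ be spanned by its first $m$ singular vectors. Norms now refer to the spaces $\mathcal H_{\bar\tau_j}$. By \eqref{eq:gap2} and the definition of $e_j$,
\begin{equation}\label{eq:loss}
\gamma\dist(h,U_j)^2\leq\|h\|^2-\|P_jh\|^2\leq e_j\|h\|^2+\dist(h,U_j)^2,
\end{equation}
and the first inequality also holds for $j=J(x)+1$.

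Let $U'$ be spanned by the first $m$ singular vectors of $P_{j+1}P_j$. For a unit vector $h\in U'$, both $\dist(h,U_j)$ and $\dist(P_jh,U_{j+1})$ are at most $(e_j/\gamma)^{1/2}$, by \eqref{eq:loss}. Since $\dim U'=\dim U_j$, every unit vector of $U_j$ also lies within $(e_j/\gamma)^{1/2}$ of $U'$. Its image under $P_j$ therefore lies within $2(e_j/\gamma)^{1/2}$ of $U_{j+1}$. On $U_j^\perp$ the norm of $P_j$ is at most $\sqrt{1-\gamma}$.

Let $a_j$ be the distance of a component $u_\alpha\in\mathcal H_{\bar\tau_j}$ from $U_j$. We have shown that
\[
a_{j+1}\leq\sqrt{1-\gamma}\,a_j+C\sqrt{e_j},
\]
and $a_0^2\leq C\omega$ by \eqref{eq:loss}. Hence $\sum a_j^2\leq C(\omega+\sum e_j)$, with sums over $0\leq j\leq J(x)$. Summing the second inequality in \eqref{eq:loss}, we obtain
\[
m-D_{\hat x}(u,\sigma_x^2)\leq C\Big(\omega+\sum_{j=0}^{J(x)}e_j(x)\Big).
\]
For $x\notin X'$ the left side equals $\sqrt\omega$. So \eqref{eq:sum} gives $\mu(X\setminus X')\leq C\sqrt\omega\to0$. Together with Step 3, this contradicts $\mu(X)=1$.
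\end{proof}

\subsection{Proof of Theorem \ref{thm:vol}}
Take a maximal subset of $\mathcal S^k_{\eps,r}\cap\mathcal B\cap M_t$, or of $\mathcal P^k_{\eps,r}\cap\mathcal B$, whose points are at mutual distance at least $r$. With all radii equal to $r$ it is admissible, of type (a) or (b) respectively. By Lemma \ref{lem:cover} it has at most $Cr^{-k}$ points. The balls of radius $r$ around them cover the set, and \eqref{eq:balls} gives the volume bounds. \qed

\begin{remark}
The restriction $k\geq n-3$ enters only in Step 2 of Lemma \ref{lem:sep}. We make no claim about the space-time volume of the lower parabolic strata.
\end{remark}

\section{Curvature estimates}\label{sec:curv}

\subsection{$\eps$-regularity}
In dimension four, let $a_1\leq a_2\leq a_3$ be the eigenvalues of either diagonal block of the curvature operator on $\Lambda^2_+\oplus\Lambda^2_-$. By Hamilton \cite[Theorem B1.1]{H}, a closed flow with positive isotropic curvature satisfies
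\begin{equation}\label{eq:pic}
a_3\leq A_1(a_1+A_2),
\end{equation}
where $A_1,A_2$ depend only on the initial metric. The first assertion of the next lemma is essentially \cite[Corollary 17.2]{B3}.

\begin{lemma}[$\eps$-regularity]\label{lem:eps}
There is $\eps=\eps(n,Y)>0$ such that every flow in $\mathcal C(n,Y)$ satisfies, on $M\times[-1,0]$ and for $0<r\leq\eps$,
\[
\{c_0\,r_{\Rm}\leq r\}\subset\mathcal P^{n-2}_{\eps,r}.
\]
If $n=4$ and \eqref{eq:pic} holds, then $\{c_0\,r_{\Rm}\leq r\}\subset\mathcal S^1_{\eps,r}$ for some $\eps=\eps(Y,A_1,A_2)>0$.
\end{lemma}

\begin{proof}
Suppose that the first assertion fails for a sequence $\eps_i\to0$. Rescale by the scale at which the definition of the stratum is violated. We obtain a blow-up sequence with a selfsimilar point $y$ such that $r_{\Rm}(y)\leq c_0^{-1}$. Moreover, $y$ is $(n-1)$-split, or it is static and $(n-3)$-split. Each case excludes the second alternative of Theorem \ref{thm:bamler}(2). So $r_{\Rm}(y)\to\infty$ along a subsequence, a contradiction.

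For the second assertion $y$ is $2$-split, so the limit must be a quotient of $\mathbb S^2\times\R^2$. There $a_1=0<a_3$, whereas \eqref{eq:pic} passes to the limit as $a_3\leq A_1a_1$.
\end{proof}

\subsection{Regularity estimates}

\begin{proof}[Proof of Theorem \ref{thm:radius}]
Take $\eps$ from Lemma \ref{lem:eps}. The space-time estimate follows from that lemma and Theorem \ref{thm:vol} when $r\leq\eps$, and from \eqref{eq:balls} when $r>\eps$.

For the estimate on $M_t$, put $r_x=c_0\,r_{\Rm}(x)$. By \eqref{eq:balls}, the set where $r_x>\eps$ contributes at most $C$. In the compact set $\overline{\mathcal B}\cap M_t\cap\{r_x\leq\eps\}$, successively choose a point of largest $r_x$ outside the balls $B(x',r_{x'})$ already chosen. The process ends, because $r_x$ is continuous and positive. We obtain a finite family $X$ whose balls cover that set. By Lemma \ref{lem:eps} it is admissible of type (c), with $k=n-2$. By \eqref{eq:rrm}, \eqref{eq:balls} and Lemma \ref{lem:cover},
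\[
\int_{\mathcal B\cap M_t}r_{\Rm}^{-2}\,d\vol_{g(t)}\leq C+C\sum_{x\in X}r_x^{n-2}\leq C.\qedhere
\]
\end{proof}

If $n=4$ and \eqref{eq:pic} holds, the same argument with $k=1$ gives
\begin{equation}\label{eq:pic3}
\int_{\mathcal B\cap M_t}r_{\Rm}^{-3}\,d\vol_{g(t)}\leq C(Y,A_1,A_2).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
On $[0,3T/4]$ all derivatives of the curvature are bounded, so only later times need attention. For $\bar t\in[3T/4,T)$, rescale the flow on $[0,\bar t]$ to the interval $[-4,0]$. The scaling factors are bounded above and below. The rescaled flows lie in one class $\mathcal C(n,Y)$, with $Y=Y(g(0),T)$, and the lower bound on the scalar curvature bounds their volumes uniformly. By \eqref{eq:balls}, $M\times[-1,0]$ is therefore covered by $C(g(0),T)$ sets $\mathcal B$.

Shi's estimates give $|\nabla^j\Rm|\leq C(n,j)\,r_{\Rm}^{-j-2}$. Theorem \ref{thm:radius} now yields \eqref{eq:main1} at time $\bar t$, and \eqref{eq:main2} on $[3\bar t/4,\bar t]$, with constants independent of $\bar t$. Letting $\bar t\to T$ proves \eqref{eq:main2}.

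Where the curvature stays locally bounded, $g(t)$ converges smoothly as $t\to T$, and Fatou's lemma gives \eqref{eq:main1} at $t=T$. Under positive isotropic curvature we use \eqref{eq:pic3} in place of Theorem \ref{thm:radius}.
\end{proof}

\begin{remark}
For a Type I flow and small $r$, the inequality $|\nabla^j\Rm|>r^{-j-2}$ forces $T-t\leq Cr^2$. If also $n=4$ and the isotropic curvature is positive, Theorem \ref{thm:main} and Markov's inequality improve the right side of \eqref{eq:main2} to $C_jr^5$. This is the weak endpoint of the remaining estimate in \cite[Theorem 1.1]{G1}.
\end{remark}

\begin{thebibliography}{99}

\bibitem{B1} R.~H. Bamler, \emph{Entropy and heat kernel bounds on a Ricci flow background}, arXiv:2008.07093.

\bibitem{B2} R.~H. Bamler, \emph{Compactness theory of the space of super Ricci flows}, Invent. Math. \textbf{233} (2023).

\bibitem{B3} R.~H. Bamler, \emph{Structure theory of non-collapsed limits of Ricci flows}, arXiv:2009.03243.

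\bibitem{CCZ} H.-D. Cao, B.-L. Chen and X.-P. Zhu, \emph{Recent developments on Hamilton's Ricci flow}, Surveys in Differential Geometry XII, International Press, 2008.

\bibitem{CJN} J. Cheeger, W. Jiang and A. Naber, \emph{Rectifiability of singular sets of noncollapsed limit spaces with Ricci curvature bounded below}, Ann. of Math. \textbf{193} (2021).

\bibitem{CN} J. Cheeger and A. Naber, \emph{Lower bounds on Ricci curvature and quantitative behavior of singular sets}, Invent. Math. \textbf{191} (2013).

\bibitem{FL1} H. Fang and Y. Li, \emph{On the structure of noncollapsed Ricci flow limit spaces}, arXiv:2510.12398.

\bibitem{FL2} H. Fang and Y. Li, \emph{Singular sets in noncollapsed Ricci flow limit spaces}, arXiv:2510.26317.

\bibitem{G1} P. Gianniotis, \emph{Regularity theory for Type I Ricci flows}, Calc. Var. Partial Differential Equations \textbf{58} (2019).

\bibitem{G2} P. Gianniotis, \emph{Splitting maps in Type I Ricci flows}, arXiv:2403.20070.

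\bibitem{G3} P. Gianniotis, \emph{Diameter bounds in 3d Type I Ricci flows}, arXiv:2510.14019.

\bibitem{GL} P. Gianniotis and K. Leskas, \emph{$L^1$ curvature bounds for Type I Ricci flows}, arXiv:2510.22660.

\bibitem{H} R.~S. Hamilton, \emph{Four-manifolds with positive isotropic curvature}, Comm. Anal. Geom. \textbf{5} (1997).

\bibitem{HN} H.-J. Hein and A. Naber, \emph{New logarithmic Sobolev inequalities and an $\eps$-regularity theorem for the Ricci flow}, Comm. Pure Appl. Math. \textbf{67} (2014).

\bibitem{JN} W. Jiang and A. Naber, \emph{$L^2$ curvature bounds on manifolds with bounded Ricci curvature}, Ann. of Math. \textbf{193} (2021).

\bibitem{KL} B. Kleiner and J. Lott, \emph{Singular Ricci flows II}, arXiv:1804.03265.

\bibitem{Le} J.-C. L\'eger, \emph{Menger curvature and rectifiability}, Ann. of Math. \textbf{149} (1999).

\bibitem{NV} A. Naber and D. Valtorta, \emph{Rectifiable-Reifenberg and the regularity of stationary and minimizing harmonic maps}, Ann. of Math. \textbf{185} (2017).

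\bibitem{P} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem{T} P. Topping, \emph{Diameter control under Ricci flow}, Comm. Anal. Geom. \textbf{13} (2005).

\end{thebibliography}

\end{document}
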